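\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,float,algorithm}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator*{\E}{\mathbf E}
\allowdisplaybreaks

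\title{Oblivious Noise Is No Harder Than Gaussian Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a black-box reduction from regression with oblivious noise to regression with Gaussian noise. It applies to every bounded function class and every distribution of examples. The labels are $y=f(x)+\xi$, where $|f|\le B$ and $\xi$ is independent of $x$. All that is known about $\xi$ is that some interval of radius $\sigma$ has probability at least $\alpha$, which may be $o(1)$. We assume no symmetry, moments or density.

We prove that a class is learnable in polynomial time under such noise, up to the unidentifiable additive constant, \emph{if and only if} it is learnable in polynomial time under Gaussian noise. This yields polynomial-time algorithms for single-index models and for neural networks with two nonlinear layers when almost all labels are corrupted. Earlier distribution-independent algorithms covered a single neuron with a known monotone activation.

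The reduction reads only the labels. It turns $n$ of them into $n$ labels with independent, zero-mean noise of magnitude $(B+\sigma)\,\polylog(n)/\alpha$, which is optimal up to the logarithmic factor. Given a few moments of the signal, which can be enumerated, it makes this noise Gaussian. The main ingredient is a Markov-type inequality for polynomials weighted by an arbitrary characteristic function.
\end{abstract}

\section{Introduction}\label{sec:intro}

Most provable algorithms for regression, from least squares to learners for neural networks, require label noise with mean zero and light tails. The oblivious noise model drops both requirements. An adversary may corrupt nearly every label by an arbitrary amount, provided that the corruptions do not depend on the examples. We study the following general form of the model.

\begin{definition}[Regression with Oblivious Noise]\label{def:model}
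A real random variable $\xi$ is \emph{$(\alpha,\sigma)$-oblivious} if $\Pr[|\xi-t|\le\sigma]\ge\alpha$ for some $t\in\R$. The learner receives independent samples $(x,y)$ with $y=f(x)+\xi$, where $\xi$ is $(\alpha,\sigma)$-oblivious and independent of $x$, and $f$ belongs to a class $\cF$ of functions with values in $[-B,B]$. The learner knows $B>0$, $\sigma\ge0$ and $\alpha>0$, but not the law of $\xi$.
\end{definition}

Diakonikolas, Karmalkar, Park and Tzamos~\cite{DKPT23a} consider the sum of $\cN(0,\sigma^2)$ and a variable that vanishes with probability $\alpha$. This sum is $(\alpha/2,\sigma)$-oblivious. As they observe, the pairs $(f,\xi)$ and $(f+A,\xi-A)$ generate the same data. We therefore measure error by
\[
\dist(h,f):=\min_{A\in\R}\|h-f-A\|_2=\sqrt{\mathrm{Var}_x[h(x)-f(x)]}.
\]

Efficient algorithms in this model have been designed for linear regression, sparse regression, PCA and generalized linear models (GLMs); see Section~\ref{sec:prior}. Two restrictions have stood in the way of a general theory.
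\begin{enumerate}[leftmargin=*]
\item \textbf{The function class.} The algorithm of~\cite{DKPT23a} allows arbitrary noise, but it needs $f(x)=g(w\cdot x)$ for a known monotone $g$. Its separating hyperplane is derived from that structure.
\item \textbf{The noise and the algorithm.} The general transfer theorem of~\cite{dNNS23} allows many classes of signals. It needs symmetric noise, and it needs the guarantee for Gaussian noise to come from a sum-of-squares certificate.
\end{enumerate}
We remove both restrictions. Every polynomial-time learner for Gaussian noise can be converted into one for oblivious noise, without looking inside it.

\subsection{Our Results}

Consider a class $\cF$ and a family of marginals, indexed by a size parameter $d$, with $B\le\poly(d)$. The family may consist of a single distribution or of all distributions. Learners must succeed with probability $2/3$ and output efficiently evaluable hypotheses.

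\begin{theorem}[Main Result]\label{thm:main}
The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item Under noise $\cN(0,S^2)$, for any given $S$ and $\Delta$, one can find $h$ with $\|h-f\|_2\le\Delta$ in time $\poly(d,S,1/\Delta)$.
\item Under $(\alpha,\sigma)$-oblivious noise, for any given $\alpha$, $\sigma$ and $\Delta$, one can find $h$ with $\dist(h,f)\le\Delta$ in time $\poly(d,\sigma,1/\alpha,1/\Delta)$.
\end{enumerate}
\end{theorem}

To our knowledge, no polynomial-time algorithm for oblivious noise was known for either of the next two classes. After rescaling, the first contains the GLMs of~\cite{DKPT23a}.

\begin{corollary}\label{cor:nets}
Let $g:\R\to[0,1]$ be non-decreasing and $R$-Lipschitz. Under any marginal and any $(\alpha,\sigma)$-oblivious noise, the following are learnable to $\dist(h,f)\le\Delta$ in time $\poly(d,k,R,\sigma,1/\alpha,1/\Delta)$:
\begin{enumerate}[label=(\alph*)]
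\item single-index models $g(w\cdot x)$ on the unit ball of $\R^d$, with $\|w\|_2\le1$ and $g$ unknown;
\item networks $g\big(\sum_{j=1}^k b_j\,\mathrm{sigmoid}(w_j\cdot x)\big)$ on the unit sphere of $\R^d$, with $\|b\|_2=\|w_j\|_2=1$ and $g$ known.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} follows from a quantitative statement that involves neither examples nor a function class. For $n\ge2$ and $0<\beta\le1/2$, set
\[
S_*(n,\beta):=\frac{B+\sigma}{\alpha}\cdot\frac{\log^{C}(n/\beta)}{\beta},\qquad \lambda:=8(B+\sigma),
\]
where $C$ is a sufficiently large absolute constant.

\begin{theorem}[Noise Conversion]\label{thm:convert}
Let $\theta\in[-B,B]^n$ be arbitrary and unknown, with average $\bar\theta$. Let $y_i=\theta_i+\xi_i$, where the $\xi_i$ are i.i.d.\ and $(\alpha,\sigma)$-oblivious with unknown law. For every $S\ge S_*(n,\beta)$ there are randomized algorithms, with expected running time $\tilde O(n/\alpha)$, that do the following.
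\begin{enumerate}[label=(\alph*)]
\item \emph{(Bounded noise.)} Given $y$, output $z\in\{\pm S\}^n$ whose law is within total variation distance $\beta$ of the product law with means $\theta_i-\bar\theta$.
\item \emph{(Gaussian noise.)} Let $D=\lceil \log n/(2\log(S/\lambda))\rceil$. Given $y$ and numbers $\tilde\mu_1,\dots,\tilde\mu_D\in[-1,1]$ with $|\tilde\mu_l-\frac1n\sum_i(\theta_i/\lambda)^l|\le n^{-1/2}$, output $z\in\R^n$ whose law is within total variation distance $\beta$ of $\cN(\theta,S^2I_n)$.
\end{enumerate}
\end{theorem}

Part (a) discards no samples and needs no side information. Any guarantee for the centered signal under independent, bounded, zero-mean noise therefore holds under oblivious noise, at noise level $\tilde O((B+\sigma)/\alpha)$. This is true for fixed as well as random designs. In part (b), a grid of at most $(\sqrt n+2)^D$ vectors contains a valid $\tilde\mu$. The grid has polynomial size once $S\ge n^{\gamma}\lambda$ for a constant $\gamma>0$. Some side information is needed in part (b); see Remark~\ref{rem:advice}.

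The noise level cannot be improved by more than the logarithmic factor.

\begin{theorem}[Necessity of the Noise Level]\label{thm:lower}
Let $\kappa=\max(B,\sigma)$, $\alpha\le1/9$, $\beta\le1/10$ and $n\ge(\kappa/\alpha B)^2$. Any procedure with the guarantee of Theorem~\ref{thm:convert}(a) or (b) has $S\ge\kappa/(40\alpha)$. This holds even if it has unbounded running time and knows the law of $\xi$ and all moments of $\theta$.
\end{theorem}

Our proof gives a large value of $C$, which we have not optimized. Theorem~\ref{thm:lower} concerns general-purpose conversions. For particular problems, such as linear regression with a Gaussian design, specialized estimators avoid the dependence on $B$~\cite{dNS21}.

\subsection{Technical Overview}

Rescale so that $B$ and $\sigma$ are small constants. We look for a bounded function $T$ with $\E_\xi[T(v+\xi)]\approx v-\bar\theta$ for all $|v|\le B$. A sign or Huber transformation gives an unknown nonlinear function of $v$ instead. That suffices for a monotone GLM, but a black-box learner needs the bias to be of order $n^{-1/2}$ times the noise level.

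\paragraph{Cancelling the Noise}
Let $\varphi(\omega)=\frac1n\sum_i\E[e^{\ii\omega y_i}]$, which we can estimate. Wherever $\varphi(\omega)\ne0$,
\[
\frac{\E_\xi[e^{\ii\omega(v+\xi)}]}{\varphi(\omega)}=\frac{e^{\ii\omega v}}{\frac1n\sum_ie^{\ii\omega\theta_i}}.
\]
The right side does not involve the noise. It is analytic near the origin, and its derivative there is $\ii(v-\bar\theta)$. We can therefore recover $v-\bar\theta$ by interpolating at $O(\log n)$ frequencies and differentiating. Using the frequency $\omega$ costs a factor $1/|\varphi(\omega)|$ in the size of $T$.

\paragraph{Finding Good Frequencies}
The difficulty is that $\varphi$ may drop from $1$ to nearly $0$ arbitrarily fast, vanish on intervals, or be concentrated on a Cantor-like set. In Theorem~\ref{thm:markov} we show that good frequencies exist regardless. If a polynomial $p$ of degree $k$ satisfies $|p\varphi|\le1$ on $[-1,1]$, then its $j$-th coefficient is at most $(\poly(k)\log(e/\alpha)/\alpha)^j$. The proof uses positivity. Since $\varphi$ is the transform of a positive measure, no window of frequencies can contribute much more than the window of the same width at the origin. We combine this with a multiscale analysis of the zeros of $p$.

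\paragraph{Reusing the Labels}
We compute $T$ from the same labels to which we apply it. This is safe because $T$ has a description of $\polylog(n)$ bits, while each output is a very noisy function of its label. A strong data processing inequality then makes the outputs nearly independent. The higher Taylor coefficients estimate higher powers of $v$, and we assemble these into the Hermite expansion of the Gaussian likelihood ratio.

\subsection{Prior Work}\label{sec:prior}

\paragraph{The Oblivious Noise Model}
Consistent estimators for linear regression appear in~\cite{BJKK17,SBRJ19,dNS21,NWL22}, and for sparse regression and PCA in~\cite{dLN21}. Statistical query lower bounds for the linear case are given in~\cite{DGKLP25}, and oblivious noise in gradients is studied in~\cite{DKPT23b}. Our starting point is the GLM algorithm of~\cite{DKPT23a}.

The closest general result is due to d'Orsi, Nasser, Novikov and Steurer~\cite{dNNS23}. They put forward the principle that oblivious noise should behave like Gaussian noise of standard deviation $(B+\sigma)/\alpha$, and they prove it for symmetric noise and sum-of-squares bounds on Gaussian complexity. We prove it for arbitrary i.i.d.\ noise and arbitrary algorithms. Their theorem also permits non-identically distributed noise and a few adaptive corruptions, which ours does not. For linear regression under moment assumptions, \cite{TLSJ26} gives a black-box reduction from infinite to finite variance.

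\paragraph{Reductions Between Statistical Models}
Entrywise changes of the noise distribution are a standard tool in average-case complexity~\cite{MW15,BBH18}. Lou, Bresler and Pananjady~\cite{LBP24} use signed kernels and rejection sampling to convert Laplace, Erlang and uniform location models into Gaussian ones. Our final sampling step follows this approach. In those works the source distribution is known and has a specific form.

\paragraph{Related Techniques}
Analytic continuation across zeros of a known characteristic function is used for deconvolution in~\cite{Mei07}; see also~\cite{BG21}. Our removal of exceptional intervals is in the spirit of Cartan's lemma~\cite{Lev96}. The contraction of information by noisy channels is used as in~\cite{DJW13}, and the use of short descriptions to justify reusing data is familiar from~\cite{DFH15}. The learners behind Corollary~\ref{cor:nets} are those of~\cite{KKKS11,GK19}.

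\section{Preliminaries}

\paragraph{Basic Notation}
We write $\ii=\sqrt{-1}$. The symbols $O(\cdot)$ and $\lesssim$ hide absolute constants, and $\tilde O(\cdot)$ also hides factors polylogarithmic in the parameters. Algorithms use exact real arithmetic and elementary functions, and can sample uniform and Gaussian variables.

\paragraph{Probability Notation}
We use the standard inequalities $2\TV(P,Q)^2\le\KL(P\|Q)\le\chi^2(P\|Q)$. The Hermite polynomials are $H_l(z)=\E_{G\sim\cN(0,1)}[(z+\ii G)^l]$. They are orthogonal under $\cN(0,1)$ and satisfy
\[
\|H_l\|_2^2=l!,\qquad |H_l(z)|\le(|z|+\sqrt l)^l,\qquad e^{tz-t^2/2}=\sum_{l\ge0}H_l(z)\,t^l/l!.
\]

\paragraph{Normalization}
In proving Theorem~\ref{thm:convert} we divide all labels by $\lambda$. Then $|\theta_i|\le1/8$ and $\xi$ is $(\alpha,1/8)$-oblivious. Put $L=\lceil\log_2(16n/\beta)\rceil$ and $\mu_l=\frac1n\sum_i\theta_i^l$. For real $|v|\le1/8$ and complex $\zeta$, define
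\[
G_v(\zeta):=\frac{e^{\zeta v}}{\frac1n\sum_ie^{\zeta\theta_i}}=\sum_{j\ge0}g_j(v)\,\zeta^j.
\]

\paragraph{Basic Technical Facts}
The first two facts are proved in Appendix~\ref{app:facts}. The other two are quoted.

\begin{fact}\label{fact:g}
On $|\zeta|\le4$, the function $G_v$ is analytic and $|G_v|\le5$. Its coefficients are real and satisfy $|g_j(v)|\le5\cdot4^{-j}$, $g_0=1$, $g_1(v)=v-\bar\theta$, and $v^l/l!=\sum_{j=0}^lg_j(v)\,\mu_{l-j}/(l-j)!$.
\end{fact}

\begin{fact}[Strong Data Processing]\label{fact:sdpi}
Let $K(\cdot\mid y)$ be a Markov kernel whose densities with respect to a probability measure $\nu$ take values in $[1-\eta,1+\eta]$, where $\eta\le1/2$. Let $P$ and $Q$ be laws on $\R^n$, with $Q$ a product law. Let $P'$ and $Q'$ be obtained by applying $K$ independently to each coordinate. Then $\KL(P'\|Q')\le4\eta^2\,\KL(P\|Q)$.
\end{fact}

\begin{fact}[$\eps$-Nets~\cite{Dud78,HW87}]\label{fact:net}
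Let $V$ be a linear space of dimension at most $k$ of real functions on a probability space. Draw $O((k/\eps)\log(e/\eps\delta))$ independent points. With probability at least $1-\delta$, every $F\in V$ that is nonpositive at all these points has $\Pr[F>0]\le\eps$.
\end{fact}

\begin{fact}[Barycentric Spanners~\cite{AK08}]\label{fact:spanner}
Given a finite set $X$ that spans $\R^k$, one can find in time $|X|\,\poly(k)$ a basis contained in $X$ in which every element of $X$ has all coordinates in $[-2,2]$.
\end{fact}

\section{Polynomials Weighted by a Characteristic Function}\label{sec:poly}

In this section $Y$ is any real random variable with $\Pr[|Y-t|\le1]\ge\alpha$ for some $t$, and $\varphi(\omega)=\E[e^{\ii\omega Y}]$.

\subsection{Frequencies Where a Polynomial Is Large}

Our key lemma says that a polynomial of low degree that equals $1$ at the origin cannot be small at all the frequencies where $\varphi$ is large.

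\begin{lemma}\label{lem:key}
There is an absolute constant $C_0$ such that every polynomial $q$ of degree at most $k$ with $q(0)=1$ satisfies
\[
\int_{\{\omega\in[-1,1]\,:\,|q(\omega)|\ge1/8\}}|\varphi(\omega)|\,d\omega\ \ge\ a:=\alpha\,(k+2)^{-C_0}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: windows.} For $r>0$ define
\[
u(r):=\sup_{t\in\R}\E\left[\frac{r}{1+r^2(Y-t)^2}\right].
\]
We have $0<u(r)\le r$ and $u(1)\ge\alpha/2$, and $u(r)/r$ is non-increasing. The function $u$ is continuous, because replacing $r$ by $r'\ge r$ changes the integrand by a factor between $r/r'$ and $r'/r$.

For a smooth compactly supported $F$, let $\check F(y)=\int F(\omega)e^{\ii\omega y}d\omega$ and
\[
I_t(F):=\int F(\omega)\varphi(\omega)e^{-\ii\omega t}\,d\omega=\E[\check F(Y-t)].
\]
Suppose that $F$ is supported in an interval of length $2r$, located anywhere, and that $|F|\le1$ and $|F''|\le A/r^2$. Integrating by parts twice gives $|\check F(y)|\le2r\min(1,A/r^2y^2)\le2(1+A)r/(1+r^2y^2)$. Hence
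\begin{equation}\label{eq:window}
|I_t(F)|\le2(1+A)\,u(r)\qquad\text{for all }t.
\end{equation}

A window at the origin attains this bound up to a constant. Let $\Phi$ be the convolution with itself of a smooth, even, nonnegative bump supported in $[-1/4,1/4]$, scaled to have maximum $1$. Then $\Phi$ is supported in $[-1/2,1/2]$, $\check\Phi\ge0$ everywhere, and $\check\Phi\gtrsim1$ on $[-1,1]$. So $I_t(\Phi(\cdot/r))\gtrsim r\Pr[|Y-t|\le1/r]$. Splitting the line into intervals of length $2/r$ shows that $u(r)\lesssim r\sup_t\Pr[|Y-t|\le1/r]$. Thus there is an absolute $c_0>0$ such that, for each $r$, some $t$ satisfies
\begin{equation}\label{eq:center}
I_t(\Phi(\cdot/r))\ge c_0\,u(r).
\end{equation}

\textbf{Step 2: a scale at which the number of zeros changes slowly.} Let $\eps\le1/4$ be an absolute constant, to be fixed in Step 4. Put $r_i=\eps^i$ for integers $i\le0$. For $i\ge0$, use continuity to choose $r_{i+1}<r_i$ with $u(r_{i+1})=\eps u(r_i)$. Since $u(r)/r$ is non-increasing, $r_{i+1}\le\eps r_i$ for all $i\in\Z$.

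Count the complex zeros of $q$ with multiplicity, and let $e_i=\log(1+\#\{\text{zeros }z:|z|\le r_i\})$. This sequence is non-increasing and lies in $[0,\log(k+1)]$. Call $i$ \emph{forward bad} if $e_i-e_j>(j-i)\log1.1$ for some $j>i$. Any finite set of forward bad indices can be covered greedily, from the left, by disjoint intervals $[i,j)$ of this kind. These have total length at most $\log(k+1)/\log1.1$, which therefore bounds the number of forward bad indices. The same bound holds for \emph{backward bad} indices, those with $e_j-e_i>(i-j)\log1.1$ for some $j<i$. So some index $0\le i_*\le21\log(k+1)$ is neither.

Put $\rho_j=r_{i_*+j}$ for $j\in\Z$, and let $N_j$ be the number of zeros with $|z|\le\rho_j$. Then $\rho_0\le1$, and for all $j\ge0$,
\begin{equation}\label{eq:slow}
1+N_j\ge1.1^{-j}(1+N_0),\qquad 1+N_{-j}\le1.1^{j}(1+N_0),\qquad u(\rho_j)=\eps^ju(\rho_0).
\end{equation}

\textbf{Step 3: $q$ is large outside some exceptional sets.} Call a zero $z$ \emph{inner} if $|z|\le\rho_1$, \emph{middle} if $\rho_1<|z|\le\rho_0$, and \emph{far} otherwise. By~\eqref{eq:slow}, the number of middle zeros is at most $0.1(1+N_1)$. Being an integer, it is at most $N_1/2$. Let $J\ge1$ be minimal with $N_{J+1}=0$; it exists because $q(0)\ne0$. Define $E_0=[-256\rho_1,256\rho_1]$ and, for $1\le j\le J$,
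\[
E_j=\{\omega\in\R:\text{ more than $N_{j+1}$ middle zeros are within distance $\rho_j$ of }\omega\}.
\]
We claim that
\begin{equation}\label{eq:large}
|q(\omega)|\ge1/8\qquad\text{whenever }|\omega|\le\rho_0/2\text{ and }\omega\notin E_0\cup\dots\cup E_J.
\end{equation}
Fix such an $\omega$, and write $|q(\omega)|=\prod_z|1-\omega/z|$.

A far zero has $|\omega/z|\le1/2$, so its factor is at least $e^{-\rho_0/|z|}$. Grouping the far zeros by annuli and using~\eqref{eq:slow},
\[
\sum_{z\text{ far}}\frac{\rho_0}{|z|}\le\sum_{j\ge0}N_{-j-1}\,\eps^j\le\frac{1.1\,(1+N_0)}{1-1.1\eps}\le2(1+N_1).
\]

For a middle zero $z$, let $j(z)\ge1$ be minimal with $|z-\omega|>\rho_{j(z)}$. For each $1\le j\le J+1$, at most $N_j$ middle zeros have $j(z)\ge j$. For $j=1$ we showed this above, and for $j\ge2$ it holds because $\omega\notin E_{j-1}$. In particular $j(z)\le J$. Processing the middle zeros in decreasing order of $j(z)$, we can thus match each one to a distinct inner zero $z'$ with $|z'|\le\rho_{j(z)}$. A matched pair with $j=j(z)$ contributes
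\[
\left|1-\frac\omega z\right|\left|1-\frac\omega{z'}\right|
\ge\frac{|z-\omega|}{|z-\omega|+|\omega|}\left(\frac{|\omega|}{\rho_j}-1\right)
\ge\frac{\rho_j}{2|\omega|}\cdot\frac{|\omega|}{2\rho_j}=\frac14,
\]
where we used $|\omega|\ge256\rho_1\ge256\rho_j$. There are at most $N_1/2$ pairs. At least $N_1/2$ inner zeros are unmatched, and each contributes at least $255$. Since $255/4>e^4$,
\[
|q(\omega)|\ge(255/4)^{N_1/2}\,e^{-2(1+N_1)}\ge e^{-2}>1/8.
\]

\textbf{Step 4: removing the exceptional sets.} Fix a smooth $b:\R\to[0,1]$ supported in $[-1,1]$ with $\sum_{l\in\Z}b(\cdot-l)=1$. For $1\le j\le J$, let $\Lambda_j$ be the set of integers $l$ for which $\rho_j[l-1,l+1]$ meets $E_j$. For each such $l$, at least $N_{j+1}+1$ middle zeros have real part in $\rho_j[l-2,l+2]$. A zero is counted for at most five values of $l$, so~\eqref{eq:slow} gives
\[
|\Lambda_j|\le\frac{5N_0}{1+N_{j+1}}\le5\cdot1.1^{j+1}.
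\]
Add to $\Lambda_1$ the integers $|l|\le257$, and put $\chi_j(\omega)=\sum_{l\in\Lambda_j}b(\omega/\rho_j-l)$. Then $0\le\chi_j\le1$, $\chi_j=1$ on $E_j$, and $\chi_1=1$ on $E_0$. With $F_j=\Phi(\cdot/\rho_0)\prod_{1\le i<j}(1-\chi_i)$, telescoping gives
\begin{equation}\label{eq:telescope}
\Phi(\cdot/\rho_0)=F_{J+1}+\sum_{j=1}^J\sum_{l\in\Lambda_j}F_j\cdot b(\cdot/\rho_j-l).
\end{equation}

The term indexed by $(j,l)$ is supported in an interval of length $2\rho_j$. It is a product of functions with values in $[0,1]$, one for each $0\le i\le j$, and the $i$-th has first and second derivatives $O(1/\rho_i)$ and $O(1/\rho_i^2)$. Since $\sum_{i=0}^j1/\rho_i\le2/\rho_j$, the product has second derivative $O(1/\rho_j^2)$. None of these constants depends on $\eps$. By~\eqref{eq:window} and~\eqref{eq:slow}, the double sum contributes to $I_t$ at most
\[
O(1)\sum_{j\ge1}(1.1\eps)^j\,u(\rho_0)\le c_0u(\rho_0)/2
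\]
in absolute value, once we fix $\eps$ small enough.

Choose $t$ as in~\eqref{eq:center} for $r=\rho_0$. Then~\eqref{eq:telescope} gives $|I_t(F_{J+1})|\ge c_0u(\rho_0)/2$. We have $0\le F_{J+1}\le1$, and by~\eqref{eq:large} this function vanishes outside the domain of integration in the lemma. The integral is therefore at least $c_0u(\rho_0)/2\ge c_0\eps^{21\log(k+1)}\alpha/4$.
\end{proof}

\subsection{A Markov-Type Inequality}

\begin{theorem}\label{thm:markov}
Let $p(\omega)=\sum_{j=0}^kp_j\omega^j$ satisfy $|p(0)|\le1$. Suppose that $|p(\omega)\varphi(\omega)|\le1$ for all $\omega\in[-1,1]$ outside a set of measure at most $a/4$, where $a$ is as in Lemma~\ref{lem:key}. Then, for an absolute constant $C_1$ and all $j$,
\[
|p_j|\le M_0^{\,j},\qquad\text{where }M_0:=(k+2)^{C_1}\,\frac{\log(e/\alpha)}{\alpha}.
\]
\end{theorem}

\begin{proof}
Let $r=1/M_0$, and suppose that $A:=\max_j|p_j|r^j>1$. The maximum is attained at some $l\ge1$. Put $q(\omega)=\sum_{j\ge l}(p_j/p_l)\omega^{j-l}$, so that $q(0)=1$ and $p_l\omega^lq(\omega)=p(\omega)-\sum_{j<l}p_j\omega^j$. For $|\omega|\ge r$,
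\[
|q(\omega)|\le\frac{|p(\omega)|}{A}\left(\frac r{|\omega|}\right)^l+\sum_{j<l}\left(\frac r{|\omega|}\right)^{l-j}\le(|p(\omega)|+k)\frac r{|\omega|}.
\]
So $|q\varphi|\le(k+1)r/|\omega|$ for $r\le|\omega|\le1$, outside the exceptional set. Lemma~\ref{lem:key} and $|\varphi|\le1$ now give
\[
a\le a/4+2r+16(k+1)\,r\log(1/r).
\]
This is false when $C_1$ is large enough in terms of $C_0$.
\end{proof}

\section{Converting the Noise}\label{sec:convert}

We now work with the normalized labels $y_i=\theta_i+\xi_i$. Let $a$ and $M_0$ be the quantities of Section~\ref{sec:poly} for degree $k=L$, with $\alpha/2$ in place of $\alpha$. Put $M=L^{C_2}/\alpha$ for a large absolute constant $C_2$. If $n>M^2$, then $\log(1/\alpha)\le L$, and hence $2(L+1)M_0\le M$.

\subsection{Calibration}

\begin{algorithm}[H]
\caption{Calibrate}\label{alg:cal}
\textbf{input:} $y_1,\dots,y_n,\alpha,\beta$. \quad\textbf{output:} functions $T_1,\dots,T_L:\R\to\R$.
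\begin{enumerate}[leftmargin=*,itemsep=1pt]
\item If $n\le M^2$, return the zero functions.
\item Let $\Omega$ consist of $0$ and $O(L^2/a)$ independent uniform points of $[-1,1]$. For each $\omega\in\Omega$, compute $\tilde\varphi(\omega)=\frac1n\sum_ie^{\ii\omega y_i}$.
\item Apply Fact~\ref{fact:spanner} to the vectors $|\tilde\varphi(\omega)|(1,\omega,\dots,\omega^L)$, $\omega\in\Omega$, to get nodes $\omega_0,\dots,\omega_L$. If the vectors do not span $\R^{L+1}$, return the zero functions.
\item Let $\ell_l(\omega)=\sum_jc_{jl}\omega^j$ be the Lagrange polynomial of the node $\omega_l$, and let $d_{jl}=c_{jl}/\tilde\varphi(\omega_l)$. If some $|d_{jl}|>2M_0^j$, return the zero functions.
\item Round the real and imaginary parts of $d_{jl}$ toward zero to multiples of $M_0^j/n$, obtaining $d'_{jl}$. Return $T_j(y)=\mathrm{Re}\big(\ii^{-j}\sum_ld'_{jl}\,e^{\ii\omega_ly}\big)$.
\end{enumerate}
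\end{algorithm}

\begin{lemma}[Calibration]\label{lem:cal}
Algorithm~\ref{alg:cal} runs in time $\tilde O(n/\alpha)$, and its output always satisfies $\|T_j\|_\infty\le M^j$. For each fixed $\Omega$, it has at most $2^{O(L^3)}$ possible outputs. With probability at least $1-\beta/4$, the output satisfies
\begin{equation}\label{eq:accurate}
\left|\E_\xi[T_j(v+\xi)]-g_j(v)\right|\lesssim M^j\sqrt{L/n}\qquad\text{for all }1\le j\le L\text{ and }|v|\le1/8,
\end{equation}
where $\xi$ is a fresh draw of the noise.
\end{lemma}

\begin{proof}
If $n\le M^2$, the zero functions satisfy~\eqref{eq:accurate} by Fact~\ref{fact:g}. Assume that $n>M^2$. Then $|\Omega|\le\poly(L)/\alpha\le2^{O(L)}$, which gives the running time. The test in Step 4 ensures that $\|T_j\|_\infty\le2(L+1)M_0^j\le M^j$. The output is specified by $L+1$ elements of $\Omega$ and $O(L^2)$ integers of magnitude at most $2n$, which gives the count.

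Let $\varphi=\E[\tilde\varphi]$. Each of the following events fails with probability at most $2^{-L}\le\beta/12$.
\begin{enumerate}[label=(E\arabic*)]
\item At least $\alpha n/2$ labels lie in one interval of radius $1$. This follows from a Chernoff bound, since $\alpha n\ge L^{2C_2}$.
\item Every real polynomial $p$ of degree at most $L$ with $|p\tilde\varphi|\le1$ on $\Omega$ satisfies this bound on $[-1,1]$ outside a set of measure at most $a/4$. To see this, condition on $y$ and apply Fact~\ref{fact:net}. The functions $p^2|\tilde\varphi|^2-1$ lie in a linear space of dimension at most $2L+2$.
\item $|\tilde\varphi(\omega)-\varphi(\omega)|\lesssim\sqrt{L/n}$ for all $\omega\in\Omega$. To see this, condition on $\Omega$ and use Hoeffding's inequality and a union bound.
\end{enumerate}

Assume that all three hold. The function $\tilde\varphi$ is the characteristic function of the empirical law of the labels. By (E1), (E2) and Theorem~\ref{thm:markov}, every real $p$ of degree at most $L$ with $|p\tilde\varphi|\le1$ on $\Omega$ has $|p_j|\le M_0^j$. Here $|p(0)|\le1$ because $0\in\Omega$.

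In particular the vectors in Step 3 span $\R^{L+1}$. Otherwise some nonzero $p$, and all its multiples, would have $p\tilde\varphi=0$ on $\Omega$. The $l$-th coordinate of the vector of $\omega$ in the chosen basis is $|\tilde\varphi(\omega)|\ell_l(\omega)/|\tilde\varphi(\omega_l)|$. So $p=\ell_l/(2|\tilde\varphi(\omega_l)|)$ satisfies $|p\tilde\varphi|\le1$ on $\Omega$. Hence $|d_{jl}|\le2M_0^j$, and the test in Step 4 is passed. For $j\ge1$ we obtain $\sum_l|c_{jl}|\le\sum_l|d_{jl}|\le M^j$.

By the definition of $G_v$, we have $\E_\xi[e^{\ii\omega(v+\xi)}]=\varphi(\omega)G_v(\ii\omega)$. Using (E3), the bound $|G_v|\le5$ and the precision of the rounding,
\[
\E_\xi\Big[\sum_ld'_{jl}\,e^{\ii\omega_l(v+\xi)}\Big]=\sum_lc_{jl}\,G_v(\ii\omega_l)+O\big(M^j\sqrt{L/n}\big).
\]
For a polynomial $P$ of degree at most $L$, the sum $\sum_lc_{jl}P(\omega_l)$ is the $j$-th coefficient of $P$. On $[-1,1]$, the function $\omega\mapsto G_v(\ii\omega)$ differs from its Taylor polynomial of degree $L$ by at most $2\cdot4^{-L}\le1/n$. So the sum on the right equals $\ii^jg_j(v)+O(M^j/n)$, which proves~\eqref{eq:accurate}.
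\end{proof}

\subsection{Generating the New Labels}

Set $T_0=1$. The next lemma lets us sample from any family of densities that are close to $1$ and linear in $g_0(\theta_i),\dots,g_L(\theta_i)$.

\begin{lemma}[Simulation]\label{lem:sim}
Let $\nu$ be a probability measure, and let $A_0,\dots,A_L$ be functions of $\nu$-mean zero with $\eta:=\sum_jM^j\|A_j\|_\infty\le1/2$. Run Algorithm~\ref{alg:cal} on $y$. Then draw each $z_i$ independently with $\nu$-density $1+\sum_jT_j(y_i)A_j$. Let $P_i$ have $\nu$-density $1+\sum_jg_j(\theta_i)A_j$. Then the law of $z$ is within total variation distance $\beta/4+O(\eta L^{3/2})$ of $P_1\otimes\dots\otimes P_n$.
\end{lemma}

\begin{proof}
All these densities lie in $[1-\eta,1+\eta]$, since $|T_j|$ and $|g_j|$ are at most $M^j$. Condition on $\Omega$. The output $W=(T_1,\dots,T_L)$ is then a function of $y$, and has entropy $O(L^3)$.

For each possible value $w$, let $K_w$ be the kernel from $y_i$ to $z_i$ that it defines. Let $R_w$ be the law of $z$ given $W=w$. Let $Q_w=\bigotimes_iQ_{w,i}$ be the law obtained by applying $K_w$ to an independent copy of $y$. The law of $y$ given $W=w$ has KL divergence $\log(1/\Pr[W=w])$ from the unconditional law of $y$, which is a product. By Fact~\ref{fact:sdpi},
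\[
\KL(R_w\|Q_w)\le4\eta^2\log(1/\Pr[W=w]).
\]
The inequalities of Pinsker and Jensen give $\E_W[\TV(R_W,Q_W)]\lesssim\eta L^{3/2}$.

If $w$ satisfies~\eqref{eq:accurate}, the densities of $Q_{w,i}$ and $P_i$ differ pointwise by $O(\eta\sqrt{L/n})$. Then $\KL(Q_{w,i}\|P_i)\lesssim\eta^2L/n$, and so $\TV(Q_w,\bigotimes_iP_i)\lesssim\eta\sqrt L$. Over the choice of $\Omega$ and $y$, the bound~\eqref{eq:accurate} fails with probability at most $\beta/4$. The triangle inequality and the convexity of $\TV$ finish the proof.
\end{proof}

The densities are at most $3/2$, so rejection sampling from $\nu$ produces each $z_i$ in $O(1)$ expected trials.

\section{Main Results}

We first prove the lower bound. We then prove the conversion theorem and apply it to learning.

\subsection{Necessity of the Noise Level}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Write $d_H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. This quantity is subadditive over products, and $\TV\le d_H$. We first find an $(\alpha,\sigma)$-oblivious $\xi$ with $d_H^2(B+\xi,-B+\xi)\le9(\alpha B/\kappa)^2$.

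If $\sigma\ge B$, take $\xi\sim\cN(0,(\sigma/3\alpha)^2)$. If $\sigma<B$, let $k=\lfloor1/\alpha\rfloor$, and for integers $|j|<k$ set $\Pr[\xi=2Bj]=(k-|j|)^2/Z$, where $Z=(2k^3+k)/3$. Then $\Pr[\xi=0]\ge1/k\ge\alpha$, and $d_H^2=2k/Z\le3/k^2\le9\alpha^2$.

Let $m=\lfloor(\kappa/\alpha B)^2/72\rfloor\ge(\kappa/\alpha B)^2/144$. Let $\theta$ have $m$ entries $B$, $m$ entries $-B$, and zeros elsewhere. The signals $\theta$ and $-\theta$ have average zero and the same moments. The corresponding laws of $y$ are within total variation distance $1/2$, and hence so are the laws of the outputs.

Under the two target laws, $\theta\cdot z$ has mean $\pm2mB^2$ and variance at most $2mB^2S^2$. Suppose that $S^2\le mB^2/10$. By Chebyshev's inequality, the sign of $\theta\cdot z$ identifies the signal with probability at least $19/20$. The target laws are then at distance at least $9/10>1/2+2\beta$, a contradiction. So $S^2>\kappa^2/(1440\alpha^2)$.
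\end{proof}

\begin{remark}\label{rem:advice}
The moments in Theorem~\ref{thm:convert}(b) cannot be omitted, even if we allow a common shift of the output. Take either $\theta=0$ with $\xi$ uniform on $\{\pm B\}$, or $\theta$ uniform on $\{\pm B\}^n$ with $\xi=0$. The labels have the same law in both cases. The required outputs have i.i.d.\ entries of variances $S^2$ and $S^2+B^2$, and the sample variance distinguishes them once $n\gg(S/B)^4$.
\end{remark}

\subsection{The Conversion Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:convert}]
Use the normalized labels, and put $s=S/\lambda$. If $C$ is large enough, then $s\ge C_3L^{5/2}M/\beta$, where the constant $C_3$ is as large as we wish. In both parts we apply Lemma~\ref{lem:sim} and multiply its output by $S$.

\textbf{Part (a).} Let $\nu$ be uniform on $\{\pm1\}$. Take $A_1(z)=z/s$ and $A_j=0$ for $j\ne1$. Then $\eta=M/s$, and $P_i$ has mean $g_1(\theta_i)/s=(\theta_i-\bar\theta)/s$. The error in Lemma~\ref{lem:sim} is at most $\beta$.

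\textbf{Part (b).} Let $\nu=\cN(0,1)$, and note that $D\le L$. For $1\le l\le D$, let $h_l$ be the function $H_l(z)\mathbf 1(|z|\le L)$ minus its $\nu$-mean. This mean has a closed form, since $H_l(z)e^{-z^2/2}$ is the derivative of $-H_{l-1}(z)e^{-z^2/2}$. We have $\|h_l\|_\infty\le2(2L)^l$. Put $\tilde\mu_0=1$ and
\[
A_j=\sum_{l=\max(j,1)}^{D}\frac{\tilde\mu_{l-j}}{(l-j)!}\cdot\frac{h_l}{s^l}.
\]
Then $\eta\le2e\sum_{l\ge1}(2LM/s)^l\lesssim LM/s$, so the error in Lemma~\ref{lem:sim} is at most $\beta/2$.

It remains to compare $P_i$ with $\cN(v/s,1)$, where $v=\theta_i$. Their $\nu$-densities are, respectively,
\[
\pi=1+\sum_{l=1}^D\frac{U_l\,h_l}{s^l}\quad\text{and}\quad\pi^*=1+\sum_{l\ge1}\frac{v^lH_l}{l!\,s^l},\qquad\text{where }U_l=\sum_{j=0}^lg_j(v)\frac{\tilde\mu_{l-j}}{(l-j)!}.
\]
Fact~\ref{fact:g} gives $|U_l-v^l/l!|\le7/\sqrt n$. The function $H_l-h_l$ is the centered version of $H_l\mathbf 1(|z|>L)$. So, with norms taken under $\nu$,
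\[
\|H_l-h_l\|_2\le\|H_l\|_4\;\nu(|z|>L)^{1/4}\le(3\sqrt l)^l\cdot2e^{-L^2/8}\lesssim(3\sqrt l)^l/\sqrt n.
\]
Using orthogonality for the terms $l>D$, and $s^{-D}\le n^{-1/2}$, we obtain
\[
\|\pi-\pi^*\|_2\lesssim\frac1{\sqrt n}\sum_{l\ge1}\Big(\frac{2L}{s}\Big)^l+\frac1{\sqrt n}\sum_{l\ge1}\frac{(3\sqrt l)^l}{l!\,s^l}+s^{-D-1}\lesssim\frac{L}{s\sqrt n}.
\]
Since $\pi\ge1/2$, we have $\KL(\cN(v/s,1)\|P_i)\le2\|\pi-\pi^*\|_2^2$. Summing over $i$ and applying Pinsker's inequality, $\bigotimes_iP_i$ is within $O(L/s)\le\beta/2$ of $\cN(\theta/s,I_n)$. Multiplying by $S=\lambda s$ undoes the normalization.
\end{proof}

\subsection{Main Algorithmic Result}

We now state the quantitative form of Theorem~\ref{thm:main}. It uses a selection procedure, Lemma~\ref{lem:select}, which is proved in Appendix~\ref{app:select}.

\begin{algorithm}[H]
\caption{Oblivious Regression from a Gaussian Learner}\label{alg:main}
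\textbf{input:} $B,\sigma,\alpha,\Delta$, and a learner $\cA$ that uses $n$ samples with noise $\cN(0,S^2)$.
\begin{enumerate}[leftmargin=*,itemsep=1pt]
\item Draw samples $(x_i,y_i)_{i=1}^n$.
\item For each $\tilde\mu$ in a grid of $[-1,1]^D$ with spacing at most $2/\sqrt n$: compute $z$ by Theorem~\ref{thm:convert}(b) with $\beta=1/20$, run $\cA$ on $(x_i,z_i)_{i=1}^n$ for at most its time bound, and clip its hypothesis to $[-B,B]$.
\item Return the hypothesis that Lemma~\ref{lem:select} selects using fresh samples.
\end{enumerate}
\end{algorithm}

\begin{theorem}[Main Result, Quantitative Form]\label{thm:detailed}
Let $S\ge S_*(n,1/20)$ and $\Delta\le B$. Suppose that $\cA$, given $n$ samples with noise $\cN(0,S^2)$, returns $h$ with $\|h-f\|_2\le\Delta$ with probability at least $9/10$. Under any $(\alpha,\sigma)$-oblivious noise and the same marginal, Algorithm~\ref{alg:main} draws
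\[
n+\tilde O\left(\frac{(B+\sigma)^2}{\alpha^2\Delta^2}\right)
\]
samples and calls $\cA$ at most $(\sqrt n+2)^D$ times, where $D=\lceil\log n/(2\log(S/\lambda))\rceil$. With probability at least $3/4$, it returns $\widehat h$ with $\dist(\widehat h,f)\le2\Delta$.
\end{theorem}

\begin{proof}
Condition on $x_1,\dots,x_n$, and put $\theta_i=f(x_i)$. The noise variables remain i.i.d. The grid point nearest to the true moment vector is a valid $\tilde\mu$, and it depends only on the $x_i$. By Theorem~\ref{thm:convert}(b), the data set produced for this grid point is within total variation distance $1/20$ of $n$ samples with noise $\cN(0,S^2)$.

Clipping does not increase $\|h-f\|_2$. So with probability at least $17/20$, some hypothesis on the list has $\dist(h,f)\le\|h-f\|_2\le\Delta$. The logarithm of the list size is $O(\log^2n)$. With the stated number of fresh samples, Lemma~\ref{lem:select} adds at most $\Delta$ to the error, except with probability $1/10$.
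\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under Gaussian noise, any constant success probability can be amplified by repetition, clipping and least-squares validation.

Assume (i). We may take $\Delta\le B$, since otherwise $h=0$ suffices. Let $P=2+d+B+\sigma+1/\alpha+1/\Delta$ and $S=C'P^2\lambda$, where $C'$ is a constant depending on the learner. At this noise level and accuracy $\Delta/2$, the learner uses $n\le(C'P)^{O(1)}$ samples. Thus $D=O(1)$. Also $S_*(n,1/20)/\lambda\le P\,\polylog(C'P)\le C'P^2$ when $C'$ is large. So Theorem~\ref{thm:detailed} gives (ii).

Assume (ii). The noise $\cN(0,S^2)$ is $(1/2,S)$-oblivious, so we can find $h$ with $\dist(h,f)\le\Delta/2$. The variable $y-h(x)$ has mean $\E[f-h]$ and variance at most $S^2+\Delta^2$. Averaging $O(1+S^2/\Delta^2)$ fresh copies estimates this mean to within $\Delta/2$ with probability $0.99$. Adding the estimate to $h$ and amplifying gives (i).
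\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nets}]
We use the following results. Suppose that the labels lie in $[0,1]$ and $\E[y\mid x]=f(x)$. Then, under any marginal, one can find $h$ with $\|h-f\|_2\le\Delta$ with high probability in time $\poly(d,k,R,1/\Delta)$. For class (a) this is the L-Isotron theorem of~\cite{KKKS11}. For class (b) it is the main theorem of~\cite{GK19}.

Given $n$ labels with noise $\cN(0,S^2)$, let $V=S\sqrt{2\log(200n)}$ and replace each $y$ by $(y+V)/(2V+1)$. With probability at least $0.99$, all noise values lie in $[-V,V]$. Conditioned on this event, the samples are i.i.d., and the new labels lie in $[0,1]$ with conditional mean $(f(x)+V)/(2V+1)$. This function is in the same class, with $g$ rescaled. Learn it to accuracy $\Delta/(2V+1)$ and undo the rescaling. A polynomial $n$ suffices, since $V$ grows only as $\sqrt{\log n}$. Hence condition (i) of Theorem~\ref{thm:main} holds.
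\end{proof}

\begin{remark}
The two forms of output in~\cite{DKPT23a} follow from a bound on $\dist$. First, among the $O(B/\Delta)$ translates of $\widehat h$ by multiples of $\Delta$ in $[-2B,2B]$, one has $L_2$ error at most $3\Delta$. Second, if $\cA$ always outputs a member of $\cF$, then so does Algorithm~\ref{alg:main}. When $\dist(\widehat h,f)\le\tau^{3/2}$, Chebyshev's inequality gives $\Pr[|\widehat h-f-A|>\tau]\le\tau$ for some $A$. Under the $(\Delta,\tau)$-identifiability condition of~\cite{DKPT23a}, this implies $\E|\widehat h-f|\le\Delta$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:main} also holds when the noise on $N$ samples is an arbitrary vector, chosen independently of the examples, with at least $\alpha N$ entries in $[-\sigma,\sigma]$. A random subsample of size at most $\sqrt N/10$ is within total variation distance $1/100$ of a sample whose noise is drawn i.i.d.\ from the entries of that vector. So the sample size grows at most quadratically.
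\end{remark}

\begin{thebibliography}{DGKLP25}
\small

\bibitem[AK08]{AK08} B.~Awerbuch and R.~Kleinberg. Online linear optimization and adaptive routing. \emph{J. Comput. Syst. Sci.}, 74(1), 2008.

\bibitem[BBH18]{BBH18} M.~Brennan, G.~Bresler, and W.~Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. In \emph{COLT}, 2018.

\bibitem[BG21]{BG21} D.~Belomestny and A.~Goldenshluger. Density deconvolution under general assumptions on the distribution of measurement errors. \emph{Ann. Statist.}, 49(2), 2021.

\bibitem[BJKK17]{BJKK17} K.~Bhatia, P.~Jain, P.~Kamalaruban, and P.~Kar. Consistent robust regression. In \emph{NeurIPS}, 2017.

\bibitem[DFH+15]{DFH15} C.~Dwork, V.~Feldman, M.~Hardt, T.~Pitassi, O.~Reingold, and A.~Roth. Generalization in adaptive data analysis and holdout reuse. In \emph{NeurIPS}, 2015.

\bibitem[DGK+25]{DGKLP25} I.~Diakonikolas, C.~Gao, D.~M. Kane, J.~Lafferty, and A.~Pensia. Information-computation tradeoffs for noiseless linear regression with oblivious contamination. arXiv:2510.10665, 2025.

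\bibitem[DJW13]{DJW13} J.~Duchi, M.~Jordan, and M.~Wainwright. Local privacy and statistical minimax rates. In \emph{FOCS}, 2013.

\bibitem[DKPT23a]{DKPT23a} I.~Diakonikolas, S.~Karmalkar, J.~Park, and C.~Tzamos. Distribution-independent regression for generalized linear models with oblivious corruptions. In \emph{COLT}, 2023. arXiv:2309.11657.

\bibitem[DKPT23b]{DKPT23b} I.~Diakonikolas, S.~Karmalkar, J.~Park, and C.~Tzamos. First order stochastic optimization with oblivious noise. In \emph{NeurIPS}, 2023. arXiv:2408.02090.

\bibitem[dLN+21]{dLN21} T.~d'Orsi, C.-H. Liu, R.~Nasser, G.~Novikov, D.~Steurer, and S.~Tiegel. Consistent estimation for PCA and sparse regression with oblivious outliers. In \emph{NeurIPS}, 2021.

\bibitem[dNNS23]{dNNS23} T.~d'Orsi, R.~Nasser, G.~Novikov, and D.~Steurer. Higher degree sum-of-squares relaxations robust against oblivious outliers. In \emph{SODA}, 2023. arXiv:2211.07327.

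\bibitem[dNS21]{dNS21} T.~d'Orsi, G.~Novikov, and D.~Steurer. Consistent regression when oblivious outliers overwhelm. In \emph{ICML}, 2021.

\bibitem[Dud78]{Dud78} R.~M. Dudley. Central limit theorems for empirical measures. \emph{Ann. Probab.}, 6(6), 1978.

\bibitem[GK19]{GK19} S.~Goel and A.~Klivans. Learning neural networks with two nonlinear layers in polynomial time. In \emph{COLT}, 2019. arXiv:1709.06010.

\bibitem[HW87]{HW87} D.~Haussler and E.~Welzl. $\eps$-nets and simplex range queries. \emph{Discrete Comput. Geom.}, 2, 1987.

\bibitem[KKKS11]{KKKS11} S.~Kakade, A.~T. Kalai, V.~Kanade, and O.~Shamir. Efficient learning of generalized linear and single index models with isotonic regression. In \emph{NeurIPS}, 2011. arXiv:1104.2018.

\bibitem[LBP24]{LBP24} M.~Lou, G.~Bresler, and A.~Pananjady. Computationally efficient reductions between some statistical models. arXiv:2402.07717, 2024.

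\bibitem[Lev96]{Lev96} B.~Ya. Levin. \emph{Lectures on Entire Functions}. American Mathematical Society, 1996.

\bibitem[Mei07]{Mei07} A.~Meister. Deconvolving compactly supported densities. \emph{Math. Methods Statist.}, 16, 2007.

\bibitem[MP09]{MP09} A.~Maurer and M.~Pontil. Empirical Bernstein bounds and sample variance penalization. In \emph{COLT}, 2009.

\bibitem[MW15]{MW15} Z.~Ma and Y.~Wu. Computational barriers in minimax submatrix detection. \emph{Ann. Statist.}, 43(3), 2015.

\bibitem[NWL22]{NWL22} T.~Norman, N.~Weinberger, and K.~Y. Levy. Robust linear regression for general feature distribution. arXiv:2202.02080, 2022.

\bibitem[SBRJ19]{SBRJ19} A.~S. Suggala, K.~Bhatia, P.~Ravikumar, and P.~Jain. Adaptive hard thresholding for near-optimal consistent robust regression. In \emph{COLT}, 2019.

\bibitem[TLSJ26]{TLSJ26} A.~Tajdini, J.~C.~H. Lee, J.~Scarlett, and K.~Jamieson. Optimal linear regression without a variance. arXiv:2611.27983, 2026.

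\end{thebibliography}

\appendix

\section{Proofs of Basic Facts}\label{app:facts}

\begin{proof}[Proof of Fact~\ref{fact:g}]
For $|\zeta|\le4$ we have $|e^{\zeta\theta_i}-1|\le e^{1/2}-1<0.65$. So the denominator of $G_v$ has modulus at least $0.35$, while the numerator has modulus at most $1.65$. This gives $|G_v|\le5$, and Cauchy's estimate bounds the coefficients. They are real because $G_v$ is real on the real axis. The identities follow by comparing coefficients in $e^{\zeta v}=G_v(\zeta)\sum_l\mu_l\zeta^l/l!$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:sdpi}]
Let $\rho$ and $\rho'$ be laws on $\R$. The densities of $K\rho$ and $K\rho'$ are at least $1/2$, and they differ pointwise by at most $2\eta\,\TV(\rho,\rho')$. Thus
\[
\KL(K\rho\|K\rho')\le\chi^2(K\rho\|K\rho')\le8\eta^2\,\TV(\rho,\rho')^2\le4\eta^2\,\KL(\rho\|\rho').
\]
Let $y\sim P$, let $z$ be the output, and write $Q=\bigotimes_iQ_i$. The law of $z_i$ given $z_{<i}$ is obtained by applying $K$ to the law of $y_i$ given $z_{<i}$. By the chain rule,
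\[
\KL(P'\|Q')\le4\eta^2\sum_i\E\big[\KL(P_{y_i\mid z_{<i}}\|Q_i)\big]\le4\eta^2\sum_i\E\big[\KL(P_{y_i\mid y_{<i}}\|Q_i)\big]=4\eta^2\,\KL(P\|Q).
\]
The second inequality follows from convexity, because $y_i$ and $z_{<i}$ are independent given $y_{<i}$.
\end{proof}

\section{Selecting a Hypothesis}\label{app:select}

\begin{lemma}\label{lem:select}
Suppose we are given $N$ functions with values in $[-B,B]$, and $m\ge2$ fresh samples as in Definition~\ref{def:model}. In polynomial time we can select one of the functions, $\widehat h$, so that with probability at least $9/10$,
\[
\dist(\widehat h,f)\le\min_h\dist(h,f)+O\Big(S_*(m,1/20)\sqrt{\log(2N)/m}\Big).
\]
\end{lemma}

\begin{proof}
Let $S=S_*(m,1/20)$, and compute $z$ by Theorem~\ref{thm:convert}(a). For a function $h$, let $h^\circ\in\R^m$ be its vector of values on the sample, minus their average. Select $\widehat h$ to minimize $\|z-h^\circ\|_2$.

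Condition on the examples. At a cost of $1/20$ in probability, we may assume that $z=f^\circ+e$, where the $e_i$ are independent, have mean zero and are bounded by $2S$. Let $h_*$ minimize $\dist(h,f)$ over the list. By Hoeffding's inequality and a union bound, with probability at least $39/40$ every $h$ on the list satisfies $e\cdot(h^\circ-h_*^\circ)\le\tau\|h^\circ-h_*^\circ\|_2$, where $\tau=O(S\sqrt{\log(2N)})$.

Put $X=\|\widehat h^\circ-f^\circ\|_2$ and $X_*=\|h_*^\circ-f^\circ\|_2$. The choice of $\widehat h$ gives
\[
X^2-X_*^2\le2e\cdot(\widehat h^\circ-h_*^\circ)\le2\tau(X+X_*),
\]
so $X\le X_*+2\tau$.

Finally, $\|h^\circ-f^\circ\|_2/\sqrt{m-1}$ is the sample standard deviation of $h-f$. For $m$ i.i.d.\ variables in $[0,1]$, the sample standard deviation is within $\sqrt{2\log(2/\delta)/(m-1)}$ of the true one with probability at least $1-\delta$~\cite[Theorem~10]{MP09}. So with probability at least $39/40$, it is within $O(B\sqrt{\log(2N)/m})$ of $\dist(h,f)$ for every $h$ on the list. Combining this with the bound on $X$ proves the lemma.
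\end{proof}

\end{document}
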